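# Self-shrinkers that are mean convex in a ball of radius $(1+o(1))\sqrt{2n}$ are cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a properly embedded self-shrinker in $\mathbb R^{n+1}$ which is mean convex in the ball of radius $\sqrt{2n}+N\sqrt{\log n}$ is a generalized cylinder, where $N$ is a universal constant. There is no restriction on the dimension and no assumption on curvature or entropy. The statement fails for the radius $\sqrt{2n}-45$, so the radius is asymptotically sharp.

## 1. Introduction

Throughout, $n\ge2$. A *shrinker* is a smooth, connected, properly embedded hypersurface $\Sigma^n\subset\mathbb R^{n+1}$ without boundary that satisfies $H=\frac12\langle x,\nu\rangle$. A *generalized cylinder* is a hyperplane through the origin or a rotation of $S^k(\sqrt{2k})\times\mathbb R^{n-k}$, $1\le k\le n$. We write $B_R$ for the open ball about the origin, and set
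$$d\gamma=(4\pi)^{-n/2}e^{-|x|^2/4}\,d\mathcal H^n|_\Sigma,\qquad \lambda=\gamma(\Sigma),\qquad \mu=\gamma/\lambda .$$
The number $\lambda$ is the entropy of $\Sigma$.

### Previous results

Huisken [Hu] and Colding–Minicozzi [CM1] showed that shrinkers with $H\ge0$ everywhere are generalized cylinders. The same conclusion is known under the following local hypotheses, each combined with an entropy bound $\lambda\le\lambda_0$.

| Source | Dimension | Hypothesis on $\Sigma\cap B_R$ | Radius |
|---|---|---|---|
| Colding–Ilmanen–Minicozzi [CIM] | all | $H\ge0$ and $\lvert A\rvert\le C$ | $R(n,\lambda_0,C)$ |
| Guang–Zhu [GZ1] | $n\le6$ | $H\ge0$ | $R(n,\lambda_0)$ |
| Guang–Zhu [GZ1] | all | $H\ge\delta>0$ | $R(n,\lambda_0,\delta)$ |

These radii come from compactness arguments and are not estimated. The later rigidity theorems in [CM2, Zh, Gh] assume that the shrinker is already close to a cylinder. To my knowledge, [GZ1] is the best previous result under local mean convexity alone.

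### New results

**Theorem A.** *There is a universal constant $N$ with the following property. Let $n\ge2$ and*
$$R=\sqrt{2n}+N\sqrt{\log n}.$$
*If a shrinker $\Sigma^n$ has $H\ge0$ on $\Sigma\cap B_R$, then it is a generalized cylinder. The statement is false for $R=\sqrt{2n}-45$.*

This removes both the dimension restriction and the entropy bound from the theorem of Guang–Zhu. It also determines the optimal radius up to an additive error $O(\sqrt{\log n})$. We deduce it from a stronger, spectral statement.

**Theorem B.** *With $N$ and $R$ as above, suppose that*
$$\int |A|^2\varphi^2\,d\mu\le\int\Big(|\nabla\varphi|^2+\big(\tfrac12+n^{-N}\big)\varphi^2\Big)d\mu\tag{S}$$
*for all Lipschitz $\varphi$ with compact support in $\Sigma\cap B_R$. Then $\Sigma$ is a generalized cylinder.*

Two ingredients are of independent interest. The first says that cylinders are isolated in $L^2$, at a distance polynomial in $1/n$.

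**Theorem C.** *There is a universal constant $N_0$ with the following property. Let $1\le k\le n$ and write $x=(z,y)\in\mathbb R^{k+1}\times\mathbb R^{n-k}$. If a shrinker satisfies*
$$\int(|z|^2-2k)^2\,d\mu+\mu(H<0)\le n^{-N_0},$$
*then it is a rotation of $S^k(\sqrt{2k})\times\mathbb R^{n-k}$.*

**Theorem D.** *Let $\Sigma^n$ be a shrinker that is not a hyperplane. Then:*

1. *$\lambda\ge1+10^{-4}$.*
2. *There is no vector $V$ with $\langle V,\nu\rangle>0$ on $\Sigma\cap B_{\sqrt{2n}+9}$.*

Part 1 is a dimension-free form of the Brakke–White entropy gap [Wh]. Part 2 was known with an unspecified radius and an entropy bound, if either $n\le6$ [GZ2] or $\langle V,\nu\rangle\ge\delta>0$ [GZ1].

### Method

We work with Gaussian integrals and lose only powers of $n$. We do not use the iteration scheme of [CIM].

Several ideas are borrowed. Combining Simons' identity with a stability inequality goes back to [SSY], and our use of $A/|A|$ is modelled on the use of $A/H$ in [Hu, CIM]. Theorem C combines three things: De Giorgi's method of integrating a set along fibres, a non-concentration estimate in the spirit of [SWX, Gh], and the second-order obstruction to deforming a cylinder (compare [Zh]). Here the obstruction takes the form of the exact identity (4.8).

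## 2. Preliminaries

We write $\Sigma=\partial\Omega$ with outward normal $\nu$. We regard $A=\nabla\nu$ as a symmetric matrix that annihilates $\nu$, and $H=\operatorname{tr}A$. Matrix norms are Hilbert–Schmidt norms. Unmarked integrals and the norms $\|\cdot\|_p$, $\|\cdot\|_{H^1}$ refer to $\mu$.

A shrinker has Euclidean volume growth [DX], which justifies integration by parts for the functions of polynomial growth used below. The operator $\mathcal L=\Delta-\frac12\langle x,\nabla\cdot\rangle$ is symmetric with respect to $\mu$. We use the standard identities (see [CM1])
$$(\mathcal L+1)(x_ix_j)=2(\delta_{ij}-\nu_i\nu_j),\qquad \operatorname{div}A=\nabla H=\tfrac12Ax,\tag{2.1}$$
$$\mathcal L\nu=-|A|^2\nu,\qquad \mathcal LH=(\tfrac12-|A|^2)H,\qquad \tfrac12\mathcal L|A|^2=|\nabla A|^2+(\tfrac12-|A|^2)|A|^2.\tag{2.2}$$
If $w>0$ solves $\mathcal Lw+qw=0$ on an open set, then multiplying by $\varphi^2/w$ gives
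$$\int q\varphi^2\le\int|\nabla\varphi|^2\tag{2.3}$$
for all $\varphi$ compactly supported in that set.

**Concentration.** By [CM1], every Gaussian area $(4\pi t)^{-n/2}\int_\Sigma e^{-|x-x_0|^2/4t}\,d\mathcal H^n$ is at most $\lambda$. In particular $\lambda\ge1$ and $\int e^{(1-1/t)|x|^2/4}\le t^{n/2}$. Markov's inequality with $t=(1+s/\sqrt{2n})^2$ gives
$$\mu\big(|x|\ge\sqrt{2n}+s\big)\le e^{-s^2/4}\qquad(s\ge0).\tag{2.4}$$
Hence $\|x\|_p\le C_p\sqrt n$ for each finite $p$.

**Poincaré inequality** (Ding–Xin [DX], Brendle–Tsiamis [BT]). For $f\in H^1(\mu)$,
$$\int f^2-\Big(\int f\Big)^2\le4\int|\nabla f|^2.\tag{2.5}$$

**Logarithmic Sobolev inequality** (Brendle [Br]; see [WXZ, BK] for noncompact shrinkers). For $f\in H^1(\mu)$,
$$\int f^2\log f^2\,d\gamma-\Big(\int f^2d\gamma\Big)\log\int f^2d\gamma\le4\int|\nabla f|^2d\gamma.\tag{2.6}$$

**Conventions for Sections 4 and 5.** We put $\epsilon=n^{-N_0}$ in Section 4 and $\epsilon=n^{-N}$ in Section 5. The letters $C,c$ denote positive universal constants, independent of $n$, $k$, $\Sigma$ and $\epsilon$.

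A number is *moderate* if its absolute value is at most $n^C$. It is *small* if its absolute value is at most $n^C\epsilon^c$. Only finitely many small numbers occur. By taking the exponent $N_0$ or $N$ large, we can make them all less than any prescribed negative power of $n$, and so less than any prescribed positive constant.

For scalar-, vector- or matrix-valued functions, $f\approx g$ means that $|f-g|$ is defined and bounded by a small number outside a set of small $\mu$-measure. The inequalities of Markov and Hölder give two rules.

* **(R1)** If $\|f\|_1$ is small, then $f\approx0$. If $f\approx0$ and $\|g\|_1$ is moderate, then $fg\approx0$.
* **(R2)** Fix $p<q$. If $f\approx0$ and $\|f\|_q$ is moderate, then $\|f\|_p$ is small.

## 3. Proof of Theorem D

### Part 1

Consider the flow $\sqrt{-t}\,\Sigma$ for $t\le-1$. For each $i$ there is a point $(x_i,t_i)$ on it, with curvature $Q_i=|A|(x_i,t_i)>0$, such that
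$$|A|\le2Q_i\quad\text{on } B_{i/Q_i}(x_i)\times[t_i-i^2/Q_i^2,\,t_i].$$
To find it, start at any point with $A\neq0$. Whenever the condition fails, move to a point of that neighbourhood where $|A|$ is more than twice as large. These points stay in a compact subset of $\{t\le-1\}$, so the process stops.

Rescale by $2Q_i$ about $(x_i,t_i)$ and pass to a limit, as in [Wh]. We obtain a smooth, properly immersed flow $M_t$, $t\le0$, with $|A|\le1$ and $|A|(0,0)=\frac12$. All derivatives of $A$ are bounded, and all Gaussian areas are at most $\lambda$.

Put $\tau=-t$, $\rho=(4\pi\tau)^{-n/2}e^{-|x|^2/4\tau}$ and $\phi=H-\langle x,\nu\rangle/2\tau$. Write $[f]=\int_{M_t}f\rho\,d\mathcal H^n$. Huisken's monotonicity formula reads
$$\tfrac{d}{dt}[f]=[(\partial_t-\Delta)f-\phi^2f].$$
Apply it to $f=1$, and to $f=|A|^2$, which satisfies $(\partial_t-\Delta)|A|^2\le2|A|^2$. This gives
$$\int_{-\infty}^0[\phi^2]\,dt\le\lambda-1,\qquad [|A|^2]\ge\tfrac14e^{-2\tau}.\tag{3.1}$$

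The drift Laplacian $\Delta_\rho=\Delta-\frac1{2\tau}\langle x,\nabla\cdot\rangle$ satisfies $\Delta_\rho\nu=\nabla\phi-|A|^2\nu$. Its Bakry–Émery Ricci tensor is $\frac1{2\tau}I+\phi A-A^2$. Summing the integrated Bochner formula over the components of $\nu$, we get
$$[|\nabla\phi|^2+|A|^4]\ge\big[\tfrac1{2\tau}|A|^2+\phi\operatorname{tr}A^3-\operatorname{tr}A^4\big].$$
Since $|A|\le1$, it follows for $\tau\le\frac18$ that
$$[|\nabla\phi|^2+\phi^2]\ge\big(\tfrac1{2\tau}-3\big)[|A|^2]\ge\tfrac16.\tag{3.2}$$

The function $w=2\tau\phi$ solves $(\partial_t-\Delta)w=|A|^2w$. Hence $\frac d{dt}[w^2]\le2[w^2]-2[|\nabla w|^2]$. Multiply by $\min(1,8t+2)$ and integrate over $[-\frac14,-\frac1{16}]$. By (3.1),
$$2\int_{-1/8}^{-1/16}[|\nabla w|^2]\,dt\le10\int_{-1/4}^{-1/16}[w^2]\,dt\le\tfrac52(\lambda-1).$$
For $\tau\ge\frac1{16}$ we have $|\nabla\phi|^2\le64|\nabla w|^2$. Integrating (3.2) over $[-\frac18,-\frac1{16}]$ therefore gives $\frac1{96}\le81(\lambda-1)$. This proves Part 1.

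### Part 2

The next lemma localizes an argument of Li–Zhao [LZ].

**Lemma 3.1.** *Let $\Sigma$ be a non-flat shrinker and $s\ge7$. Let $\eta$ equal $1$ on $B_{\sqrt{2n}+s}$, vanish outside $B_{\sqrt{2n}+s+1}$, and be linear in $|x|$ in between. Then $\int|A|^2\eta^2\ge10^{-5}$.*

*Proof.* Let $\Phi=(4\pi)^{-n/2}e^{-|x|^2/4}$. For a unit vector $e$,
$$\int\langle\nu,e\rangle\,d\gamma=\int_\Omega\partial_e\Phi\,dx\le\int_{\mathbb R^{n+1}}(\partial_e\Phi)_+\,dx=1.$$
So $|\int\nu|\le1/\lambda$. Put $\theta=e^{-49/4}<5\cdot10^{-6}$. Apply (2.5) to the components of $\eta\nu$ and use (2.4):
$$4\int|A|^2\eta^2+4\theta\ge1-\theta-(\lambda^{-1}+\theta)^2\ge1-\lambda^{-2}-4\theta.$$
By Part 1, $1-\lambda^{-2}\ge1.9\cdot10^{-4}$, and the lemma follows. ∎

Suppose $\langle V,\nu\rangle>0$ on $\Sigma\cap B_{\sqrt{2n}+9}$. With $s=7$, (2.2)–(2.4) give $\int|A|^2\eta^2\le\int|\nabla\eta|^2\le\theta$. This contradicts Lemma 3.1. ∎

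## 4. Proof of Theorem C

Let $u=|z|^2-2k$ and write $\nu=(\nu_z,\nu_y)$. By (2.1),
$$(\mathcal L+1)u=2|\nu_y|^2,\qquad |\nabla u|=2|z^T|\ge2|z||\nu_y|.\tag{4.1}$$
Rotate the splitting so as to minimize $D=\|u\|_2$. Then $D^2\le\epsilon$, and minimality gives
$$\int u\,\langle My,z\rangle=0\quad\text{for every linear map } M:\mathbb R^{n-k}\to\mathbb R^{k+1}.\tag{4.2}$$
If $D=0$, then $\Sigma$ is the cylinder $\mathcal C=\{u=0\}$. We assume $D>0$ and derive a contradiction.

Put $r=|z|$, $r_0=\sqrt{2k}$ and $\omega=z/r$.

### Step 1. Non-concentration

Where $|u|\le1$ we have $r\ge1$. Treating the cases $|u|\le1$ and $|u|>1$ separately, we obtain from (4.1) that
$$|\nu_y|\le\tfrac12|\nabla u|+|u|,\qquad 2|u||\nu_y|^2\le\tfrac12|\nabla u|^2+2u^2.\tag{4.3}$$
Test (4.1) against $|u|^{p-2}u$, where $p\ge2$. By (4.3),
$$(p-\tfrac32)\int|u|^{p-2}|\nabla u|^2\le3\int|u|^p.$$
Now (2.6) with $f=|u|^{p/2}$ gives $\frac d{dp}\log\|u\|_{L^p(\gamma)}\le6$. Therefore
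$$\|\nabla u\|_2+\|\nu_y\|_2\le CD,\qquad\|u\|_4\le C\lambda^{1/4}D.\tag{4.4}$$

In particular $r\approx r_0$, $z^T\approx0$ and $\nu_y\approx0$, so $|\langle\omega,\nu\rangle|\approx1$. Also $r\langle\omega,\nu\rangle=2H-\langle y,\nu_y\rangle\approx2H$, and $\mu(H<0)\le\epsilon$. Hence $\nu\approx\omega$.

### Step 2. Projection to the cylinder

Let $\mu_0$, $\lambda_{\mathcal C}$ and $\mathcal L_0$ be the Gaussian probability measure, entropy and drift Laplacian of $\mathcal C$. We have $\lambda_{\mathcal C}<2$ [St], so $\beta:=\lambda_{\mathcal C}/\lambda\le2$. Set
$$\pi(z,y)=(r_0\omega,y),\qquad w=(r_0/r)^ke^{u/4},\qquad\Sigma'=\Sigma\cap\{|u|<1\}.$$
On $\Sigma'$ we have $|w-1|+|r/r_0-1|\le C|u|$. Define $j=w\langle\omega,\nu\rangle$ on $\Sigma'$ and $j=0$ elsewhere. Then $|j|\le C$ and $j\approx1$. The area formula says
$$\int g\,|j|\,d\mu=\beta\int_{\mathcal C}\ \sum_{x\in\Sigma'\cap\pi^{-1}(p)}g(x)\,d\mu_0(p).\tag{4.5}$$

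For almost every $p$, the ray $\pi^{-1}(p)$ meets $\Sigma$ transversally. Since $\Sigma=\partial\Omega$, the signs of $j$ alternate along $\Sigma'\cap\pi^{-1}(p)$. Taking $g=\operatorname{sgn}j$ gives $\beta\ge\int j\ge\frac12$. Thus $\lambda\le4$, and (4.4) gives $\|u\|_4\le CD$.

Let $\Sigma''$ consist of the points of $\Sigma'$ that have $|u|\le\frac12$, have $j>0$, and are the only point of $\Sigma'$ on their ray. If a transversal ray contains two or more points of $\Sigma'$, at least a third of them have $j<0$. Since $\int j_-$ is small, (4.5) shows that $\mu(\Sigma\setminus\Sigma'')$ is small. Using (4.5) again,
$$\|g\|_{L^1(\mu_0)}\text{ small}\quad\Longrightarrow\quad g\circ\pi\approx0.\tag{4.6}$$

Fix $G\in C_c^\infty(-1,1)$ with $G(s)=s$ for $|s|\le\frac12$. For almost every $p=(r_0\omega,y)\in\mathcal C$, define
$$U(p)=\int_0^\infty1_\Omega(r\omega,y)\,\partial_r\big(G(r^2-2k)\big)\,dr=\sum_{x\in\Sigma'\cap\pi^{-1}(p)}\operatorname{sgn}j(x)\,G(u(x)).$$
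Then $U\circ\pi=u$ on $\Sigma''$. The sum is alternating, $u$ is monotone along the ray, and $G$ is Lipschitz. So $|U(p)|\le C\max|u(x)|$, the maximum being over the points in the sum. By (4.5), the function $v=U/D$ satisfies $\|v\|_{L^4(\mu_0)}\le C$.

### Step 3. An approximate Jacobi equation

We claim that there is a small number $\theta$ such that
$$\Big|\int_{\mathcal C}v\,(\mathcal L_0+1)\varphi\,d\mu_0\Big|\le\theta\|\varphi\|_{C^1}\tag{4.7}$$
for every bounded smooth $\varphi$ on $\mathcal C$ with bounded derivatives.

Normalize $\|\varphi\|_{C^1}=1$, and let $\tilde\varphi=\varphi\circ\pi$. Write $(\nabla_S\varphi,\nabla_y\varphi)$ for the gradient of $\varphi$ at $\pi(x)$, and put
$$W=\big(\tfrac r{r_0}\nabla_S\varphi,\nabla_y\varphi\big),\qquad W'=\big(\tfrac{r_0}r\nabla_S\varphi,\nabla_y\varphi\big).$$
Both fields are orthogonal to $\omega$. The field $W'$ is the Euclidean gradient of $\tilde\varphi$. The field $W$ is the lift of $\nabla\varphi$ in the product coordinates $(p,r)$.

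In these coordinates
$$d\mu_0\,dr=\lambda_{\mathcal C}^{-1}\,w\,(4\pi)^{-n/2}e^{-|x|^2/4}dx,$$
and the divergence of $2rG'(u)W$ with respect to this measure is $2rG'(u)\mathcal L_0\varphi$. The divergence theorem on $\Omega$ and (4.5) give
$$\beta\int_{\mathcal C}U(\mathcal L_0+1)\varphi\,d\mu_0=\int\Big(2rG'(u)\,w\langle W,\nu\rangle+jG(u)\tilde\varphi\Big).$$

Next, test (4.1) against $G'(u)\tilde\varphi$. Since $\langle\nabla u,\nabla\tilde\varphi\rangle=-2r\langle\omega,\nu\rangle\langle W',\nu\rangle$, we get
$$\int\Big(2rG'(u)\langle\omega,\nu\rangle\langle W',\nu\rangle+uG'(u)\tilde\varphi\Big)=\int\big(2|\nu_y|^2G'(u)+G''(u)|\nabla u|^2\big)\tilde\varphi.$$
By (4.4), the right side is at most $CD^2$ in absolute value.

Subtract the two identities. On $\Sigma'$ put $e=|u|+|\nu-\omega|$. Then:

* The vector $wW-\langle\omega,\nu\rangle W'$ is orthogonal to $\omega$ and has length at most $Ce$.
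* The component of $\nu$ orthogonal to $\omega$ has length $|\nabla u|/2r$.
* $|jG(u)-uG'(u)|\le Ce|u|$.

The total error is therefore at most $CD^2+C\int_{\Sigma'}e\,(|\nabla u|+|u|)$. Since $\|e\|_{L^2(\Sigma')}$ is small, (4.4) yields (4.7).

### Step 4. The function $u/D$ is close to a quadratic polynomial in $y$

The Bakry–Émery Ricci tensor of $\mathcal C$ is nonnegative, so $\|\nabla e^{t\mathcal L_0}g\|_\infty\le t^{-1/2}\|g\|_\infty$ [BGL, §4.7]. For $g\in C_c^\infty(\mathcal C)$, take $\varphi=\int_0^1e^{t(\mathcal L_0+1)}g\,dt$. Then
$$\|\varphi\|_{C^1}\le C\|g\|_\infty,\qquad(\mathcal L_0+1)\varphi=e^{\mathcal L_0+1}g-g.$$
By (4.7) and duality, $e^{\mathcal L_0+1}v-v$ is small in $L^1(\mu_0)$. It is bounded in $L^4(\mu_0)$, so it is small in $L^2(\mu_0)$.

The eigenvalues of $-\mathcal L_0$ have the form $\frac{i(i+k-1)}{2k}+\frac l2$ with integers $i,l\ge0$. The value $1$ arises only from $(i,l)=(0,2)$ and $(1,1)$. All other eigenvalues differ from $1$ by at least $1/n$. Hence $\|v-q_1-q_2\|_{L^2(\mu_0)}$ is small, where
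$$q_1=\langle Ey,y\rangle-2\operatorname{tr}E,\qquad q_2=\langle My,z\rangle$$
are the projections of $v$ onto these two mutually orthogonal spaces. (Both vanish if $k=n$.) The matrix $E$ is symmetric. The squared $L^2(\mu_0)$ norms of $q_1$ and $q_2$ are $8|E|^2$ and $\frac{4k}{k+1}|M|^2$, so $|E|+|M|\le C$.

By (4.5) and (4.2),
$$\beta\int_{\mathcal C}q_2^2\,d\mu_0=\beta\int_{\mathcal C}vq_2\,d\mu_0=\int\frac uD\Big(j\,\frac{G(u)}u\,\frac{r_0}r-1\Big)q_2.$$
The bracket, understood to be $-1$ off $\Sigma'$, is bounded and $\approx0$. So the right side is small, and therefore $\|v-q_1\|_{L^2(\mu_0)}$ is small.

Since $q_1\circ\pi=q_1$, (4.6) shows that the function
$$f=u/D-q_1$$
on $\Sigma$ satisfies $f\approx0$. Its $L^4$ norm is moderate, so $\|f\|_2$ is small by (R2).

### Step 5. The obstruction

By (2.1), $(\mathcal L+1)q_1=-2\langle E\nu_y,\nu_y\rangle$. Together with (4.1) and (4.4), this gives $\|(\mathcal L+1)f\|_2\le C$. Hence
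$$\|\nabla f\|_2^2=\|f\|_2^2-\int f(\mathcal L+1)f$$
is small.

The $y$-component of $\frac12\nabla f$ is $-\langle z,\nu\rangle\nu_y/D-Ey+\langle Ey,\nu\rangle\nu_y$. We know that $\langle z,\nu\rangle\approx r_0$ and $\|\nu_y/D\|_2\le C$. Therefore
$$Z:=-r_0\nu_y/D\approx Ey.$$
By (4.3), $|Z|\le r_0(|\nabla f|+|\nabla q_1|+|u|/D)$. The first term is small in $L^2$, and the other two are moderate in $L^4$. So $Z$ has small $L^2$ norm on the exceptional set, and $\|Z-Ey\|_2$ is small.

The function $\psi=|x|^2-2n$ satisfies $(\mathcal L+1)\psi=0$. Testing (4.1) against it gives
$$\int(|x|^2-2n)\,|\nu_y|^2=0.\tag{4.8}$$
We have $|x|^2|Ey|^2\approx|x|^2|Z|^2$. The left side has moderate $L^2$ norm and the right side is nonnegative. So, up to small additive errors,
$$\int|x|^2|Ey|^2\le\int|x|^2|Z|^2=2n\int|Z|^2\le2n\int|Ey|^2.$$
That is, $\int\psi|Ey|^2$ is bounded above by a small number. On the other hand,
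$$\int\psi|Ey|^2=\int\langle\nabla\psi,\nabla|Ey|^2\rangle=4\int|Ey|^2-4\int\langle x,\nu\rangle\langle E^2y,\nu_y\rangle,$$
and the last integral is small.

So $\|Ey\|_2$ is small, and hence so is $\|\nabla q_1\|_2$. The mean $\int q_1=-2\int\langle E\nu_y,\nu_y\rangle$ is also small. By (2.5), $\|q_1\|_2$ is small. But then
$$1=\|u/D\|_2\le\|f\|_2+\|q_1\|_2$$
is small, which is impossible when $N_0$ is large. ∎

## 5. Proof of Theorem B

We first prove a stability form of the Abresch–Langer theorem [AL], which says that the only closed embedded shrinking curve is the circle of radius $\sqrt2$. The lemma concerns plane curves, so its constant does not depend on $n$.

**Lemma 5.1.** *For each $c>0$ there is $L$ with the following property. Let $\Gamma\subset\mathbb R^2$ be a smooth, connected, properly embedded curve without boundary. Let $\sigma:\mathbb R\to\Gamma$ be a unit speed parametrization, periodic if $\Gamma$ is closed. Let $\mathbf m$ be a unit normal, and define $\kappa$ by $\mathbf m'=\kappa\sigma'$. If $\langle\sigma,\mathbf m\rangle e^{-|\sigma|^2/4}\ge c$ at $s=0$, then*
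$$\big||\sigma(0)|^2-2\big|\le L\int_{-L}^L\big|\kappa-\tfrac12\langle\sigma,\mathbf m\rangle\big|\,ds.$$

*Proof.* Suppose $\sigma_i$ violates the inequality with $L=i$, and let $e_i$ be the corresponding integral. The points $\sigma_i(0)$ are bounded, so $e_i\to0$. By Gronwall's inequality, a subsequence converges in $C^1_{\rm loc}$ to a solution $\sigma$ of $\kappa=\frac12\langle\sigma,\mathbf m\rangle$.

Along $\sigma$, the quantity $\langle\sigma,\mathbf m\rangle e^{-|\sigma|^2/4}$ is a constant, at least $c$. Thus $\sigma$ is a polar graph $r(\vartheta)$, $\vartheta\in\mathbb R$, and
$$r''=r+2r'^2/r-\tfrac12r(r^2+r'^2).\tag{5.1}$$
The first integral $r^2(r^2+r'^2)^{-1/2}e^{-r^2/4}$ has compact positive level sets, and its only critical point is the equilibrium $(\sqrt2,0)$. So $r$ is periodic.

Rotate so that $\sigma_i(0)$ has polar angle $0$. On any bounded interval of angles, $\sigma_i$ is a polar graph $r_i$ for large $i$. By embeddedness, $r_i(\vartheta+2\pi)-r_i(\vartheta)$ either vanishes identically or never vanishes there. Hence $r(\vartheta+2\pi)-r(\vartheta)$ does not change sign. It is periodic with mean zero, so it vanishes. Thus $\sigma$ is closed and embedded, and $r\equiv\sqrt2$ by [AL].

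Let $d_i=|r_i(0)-\sqrt2|+|r_i'(0)|$. Then $d_i>0$, $d_i\to0$ and $e_i/d_i\to0$. On bounded intervals, $r_i$ solves (5.1) up to an error of $L^1$ norm $O(e_i)$. By Gronwall's inequality, a subsequence of $(r_i-\sqrt2)/d_i$ converges to a nonzero solution of the linearized equation $\xi''+2\xi=0$. As before, $\xi(\vartheta+2\pi)-\xi(\vartheta)$ cannot change sign. This is a contradiction, because $\sqrt2$ is not an integer. ∎

Now let $\Sigma$ be non-flat and satisfy (S). We will verify the hypothesis of Theorem C. For $N\ge16$, (2.4) gives
$$\mu(|x|\ge R-N/4)\le\epsilon.\tag{5.2}$$
For $i=1,2,3$, let $\eta_i$ equal $1$ on $B_{R-i-1}$, vanish outside $B_{R-i}$, and be linear in $|x|$ in between. Put
$$\eta=\eta_2,\qquad a=|A|,\qquad b=a\eta.$$

### Step 1. The function $b$ is almost a first eigenfunction

Define
$$Q(\varphi,\psi)=\int\Big(\langle\nabla\varphi,\nabla\psi\rangle+(\tfrac12+\epsilon-a^2)\varphi\psi\Big).$$
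By (S), $Q$ is positive semidefinite on functions with compact support in $B_R$. Apply (S) to $\eta$ and to $\eta_1-\eta_3$, and use Lemma 3.1. This gives
$$10^{-5}\le\int b^2\le1,\qquad\int a^2|\nabla\eta|^2\le2\epsilon.$$
Multiply the last identity in (2.2) by $\eta^2$ and integrate:
$$Q(b,b)+\int\eta^2\big(|\nabla A|^2-|\nabla a|^2\big)=\int a^2|\nabla\eta|^2+\epsilon\int b^2\le3\epsilon.\tag{5.3}$$
Both terms on the left are nonnegative.

For any bounded Lipschitz $\psi$ we have $Q(b,\psi)=Q(b,\eta_1\psi)$ and $Q(\eta_1\psi,\eta_1\psi)\le3\|\psi\|_{H^1}^2$. The Cauchy–Schwarz inequality for $Q$ yields
$$|Q(b,\psi)|\le3\sqrt\epsilon\,\|\psi\|_{H^1}.\tag{5.4}$$
Taking $\psi=1$ gives $\int b^3\le\int a^2b\le2$. Hölder's inequality gives $\int b^2\le(\int b^{1/2})^{2/5}(\int b^3)^{3/5}$, so $\int b^{1/2}\ge c$.

### Step 2. The function $b$ is rarely close to zero

Let $\delta=\epsilon^{1/10}$, $q=\pm\frac14$ and $f_\pm=(b+\delta)^q$. Then $\|f_\pm\|_2\ge c$, by Step 1 for $f_+$ and by Jensen's inequality for $f_-$.

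Take $\psi=(b+\delta)^{2q-1}$ in (5.4). We have $\|\psi\|_{H^1}\le6\delta^{-5/4}\|f_\pm\|_{H^1}$ and $(1-2q)/q^2\ge8$. Therefore
$$8\|\nabla f_\pm\|_2^2\le(\tfrac12+\epsilon)\|f_\pm\|_2^2+18\epsilon^{3/8}\|f_\pm\|_{H^1}.$$
For large $N$ this implies $\|\nabla f_\pm\|_2^2\le\frac1{12}\|f_\pm\|_2^2$. By (2.5), the variance of $f_\pm$ is at most $\frac13\|f_\pm\|_2^2$, so its squared mean is at least $\frac23\|f_\pm\|_2^2$. Splitting each function into its mean and the remainder, we get
$$1=\int f_+f_-\ge\big(\tfrac23-\tfrac13\big)\|f_+\|_2\|f_-\|_2.$$
Hence $\|f_-\|_{H^1}\le C$. That is,
$$\int\Big((b+\delta)^{-1/2}+(b+\delta)^{-5/2}|\nabla b|^2\Big)\le C.$$
It follows that $\mu(b\ge c_1)\ge\frac34$ for a universal $c_1>0$. It also follows that the cutoff $\zeta=\min\{1,(b/\delta-1)_+\}$ satisfies
$$\mu(\zeta\ne1)+\int|\nabla\zeta|^2\le C\delta^{1/2}.\tag{5.5}$$

### Step 3. Finding the axis

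Where $a>0$, define
$$T=A/a,\qquad h=\operatorname{tr}T,\qquad S=hT^2-T,\qquad P=hT+\nu\otimes\nu.$$
Here $|T|=1$ and $|h|\le\sqrt n$. The covariant derivative of $T$ satisfies $a^2|\nabla T|^2=|\nabla A|^2-|\nabla a|^2$. So (5.3) gives
$$\int_{\{b\ge\delta\}}|\nabla T|^2\le3\epsilon^{4/5}.\tag{5.6}$$

Simons' identity says that $\nabla_i\nabla_jA_{il}-\nabla_j\nabla_iA_{il}=(HA^2-a^2A)_{jl}$. The commutator of covariant derivatives is linear over functions, so
$$\nabla_i\nabla_jT_{il}-\nabla_j\nabla_iT_{il}=a^2S_{jl}.$$
Multiply by $\zeta^2S_{jl}$ and integrate by parts. Since $|S|\le C\sqrt n$ and $|\nabla S|\le C\sqrt n\,|\nabla T|$,
$$\int\zeta^2a^2|S|^2\le n^C\int_{\{b\ge\delta\}}|\nabla T|\big(|\nabla T|+|\nabla\zeta|+|x|\big)\le n^C\epsilon^{2/5}.\tag{5.7}$$
On the support of $\zeta$ we have $a^2\ge\epsilon^{1/5}$. Hence $S\approx0$.

The derivative of $P$, as an ambient matrix, in a tangent direction $e_i$ is
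$$\partial_iP=\nabla_i(hT)-a\,(Se_i\otimes\nu+\nu\otimes Se_i).$$
By (5.5)–(5.7), the gradients of $\zeta h$ and of the entries of $\zeta P$ are small in $L^2$. By (2.5), there are a constant $\bar h$ and a constant symmetric matrix $\bar P$ with $h\approx\bar h$ and $P\approx\bar P$.

Since $P^2-P=hS\approx0$, the norm of $\bar P^2-\bar P$ is small. So $P\approx P_0$ for a constant orthogonal projection $P_0$. Let $k+1$ be its rank. Then $h^2=\operatorname{tr}P-1\approx k$. From $\langle S,T\rangle=h\operatorname{tr}T^3-1$ we get $|h|\ge1-|S|$, so $1\le k\le n$.

After reversing $\nu$ if necessary, $h\approx\sqrt k$. Since $H=ha$, the measure $\mu(H<0)$ is small.

Put $z=P_0x$, $y=x-z$ and $u=|z|^2-2k$. From $P\nu=\nu$ and $Px=hTx+\langle x,\nu\rangle\nu$ we obtain
$$\nu_y\approx0,\qquad z^T\approx hTx,\qquad\langle z,\nu\rangle\approx2H.\tag{5.8}$$
By (4.1), $\int u=2\int|\nu_y|^2$ is small. It remains to show that $\|u\|_2$ is small.

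### Step 4. The case $k\ge2$

Let $Y=\nabla\log a$. By (2.1),
$$TY+\operatorname{div}T=hY+\nabla h=\tfrac12Tx.$$
The first equality gives $(h-1)|Y|\le n^C|\nabla T|$. Since $h\approx\sqrt k\ge\sqrt2$, we get $Y\approx0$. The second equality then gives $Tx\approx0$.

By (5.8), $\nabla u=2z^T\approx0$, so $\|\nabla u\|_2$ is small by (R2). By (2.5), $\|u\|_2$ is small.

### Step 5. The case $k=1$

Let $J=He^{-|z|^2/4}$. Then
$$\nabla J=\tfrac12e^{-|z|^2/4}(Ax-Hz^T).$$
Since $h\approx1$, (5.8) gives $\eta\nabla J\approx0$. Also $|\eta\nabla J|\le\sqrt n\,b|x|$, which is moderate in $L^{5/2}$ because $\int b^3\le2$. By (R2) and (5.2), $\|\nabla(\eta J)\|_2$ is small. Hence $J\approx\bar J$ for a constant $\bar J$.

We have $\int|z|^2\le4$, so $\mu(|z|\le4)\ge\frac34$. We also have $\mu(b\ge c_1)\ge\frac34$ and $H\approx b$. Therefore $\bar J\ge c$. By (5.8), there is a universal $c_2>0$ such that $\langle z,\nu\rangle e^{-|z|^2/4}\ge c_2$ outside a set of small measure.

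Let $L=L(c_2)$ be given by Lemma 5.1, and take $N\ge4(L+3)$. By (5.2), the set
$$\mathcal G=\big\{x\in\Sigma\cap B_{R-3-L}:\ |\nu_z|\ge\tfrac12,\ \ \langle z,\nu\rangle e^{-|z|^2/4}\ge c_2\big\}$$
has complement of small measure. On $\mathcal G$ we have $|z|\le C$.

By Sard's theorem, for almost every $y$ the slice $\Gamma_y=\{z:(z,y)\in\Sigma\}$ is a smooth, properly embedded one-dimensional submanifold of $\mathbb R^2$. Its normal is $\mathbf m=\nu_z/|\nu_z|$. If $\mathbf t$ is its unit tangent, its curvature is $\kappa=A(\mathbf t,\mathbf t)/|\nu_z|$.

Apply Lemma 5.1 at each point of $\mathcal G$ in the slice. The arc in the lemma stays in $B_{R-3}$, and the Gaussian weight varies along it by at most a universal factor. Integrate the resulting inequality along each component of $\Gamma_y$, using Fubini's theorem, and then integrate over $y$. The Jacobian of $y:\Sigma\to\mathbb R^{n-1}$ is $|\nu_z|$, so the coarea formula gives
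$$\int_{\mathcal G}|u|\,|\nu_z|\le C\int_{B_{R-3}\cap\{\nu_z\ne0\}}\big|A(\mathbf t,\mathbf t)-\tfrac12\langle z,\nu\rangle\big|.\tag{5.9}$$

Now $hT(\mathbf t,\mathbf t)=P(\mathbf t,\mathbf t)\approx P_0(\mathbf t,\mathbf t)=1$ and $h\approx1$. Hence
$$A(\mathbf t,\mathbf t)\approx b\approx H\approx\tfrac12\langle z,\nu\rangle.$$
The integrand on the right of (5.9) is at most $b+|x|$, which is moderate in $L^3$. By (R2), the right side of (5.9) is small. So $u\approx0$, and $\|u\|_2$ is small by (R2).

### Conclusion

In both cases $\|u\|_2^2+\mu(H<0)\le n^C\epsilon^c$. This is at most $n^{-N_0}$ when $N$ is a sufficiently large universal constant. Theorem C now shows that $\Sigma$ is a cylinder. ∎

## 6. Proof of Theorem A

### Rigidity

Suppose first that $H$ vanishes somewhere in $\Sigma\cap B_R$. By (2.2), the strong maximum principle and unique continuation, $H\equiv0$. Then $\langle x,\nu\rangle\equiv0$, so $\Sigma$ is a smooth cone, and hence a hyperplane.

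Otherwise $H>0$ on $\Sigma\cap B_R$. Then (2.2) and (2.3) give (S), and Theorem B applies.

### Sharpness

For every $n\ge2$ there is a rotationally symmetric shrinker $S^1\times S^{n-1}$ whose profile curve bounds a compact convex set
$$K=\{(r,y):r_1\le r\le r_2,\ |y|\le f(r)\}\subset(0,\infty)\times\mathbb R.$$
Such tori were first constructed by Angenent [An]. For a construction with symmetric convex profile, due to Drugan–Nguyen, see [DLN, §4].

We claim that $r_1>\sqrt{2n}-45$. Put $r_*=\sqrt{2n-2}$; we may assume $r_*\ge8$. Let $g(r)=(r^2-r_*^2)/2r$. If $\mathbf m$ is the outward normal of $K$ and $\kappa\ge0$ is the curvature of $\partial K$, the shrinker equation reads
$$\kappa=\langle(g(r),y/2),\mathbf m\rangle,\qquad\text{equivalently}\qquad f''=(1+f'^2)(gf'-f/2).$$

Evaluating at the tips $(r_1,0)$ and $(r_2,0)$ shows that $r_1\le r_*\le r_2$. Moreover, some tip satisfies $|r_i-r_*|<3$. This is clear if $r_*$ is an endpoint. Otherwise, suppose $f'(r_*)\le0$. Then concavity gives $f''\le-f/2$ on $(r_*,r_2)$, so $r_2-r_*\le\pi/\sqrt2$ by Sturm comparison. If instead $f'(r_*)\ge0$, the same argument gives $r_*-r_1\le\pi/\sqrt2$.

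Consider the arc of length $\pi/14$ starting upward from that tip. On it, $|r-r_*|\le4$ and $|y|\le1$, so $|g|\le6$ and $\kappa\le7$. Hence
$$\max f\ge\int_0^{\pi/14}\cos7s\,ds=\tfrac17.$$
Since $g'\ge\frac12$, the divergence theorem and convexity give
$$2\pi=\int_{\partial K}\kappa\,ds=\int_K\big(g'+\tfrac12\big)\,dr\,dy\ge|K|\ge(r_2-r_1)\max f.$$
Thus $r_2-r_1\le14\pi<44$, and $r_1>r_*-44>\sqrt{2n}-45$, as claimed.

Orient the torus by the normal pointing into the solid torus. Let $d\ge r_1$ be its distance from the origin. At the closest points, $H=d/2>0$. So for some $R>d>\sqrt{2n}-45$, the set $\Sigma\cap B_R$ is nonempty and $H>0$ on it, although $\Sigma$ is not a generalized cylinder. ∎

I do not know whether the term $N\sqrt{\log n}$ in Theorem A can be replaced by a constant, as it can in the graphical case.
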